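\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\girth}{girth}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}

\title{A path series method for bounding the length of words in the lower central series of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the shortest nontrivial word in the $n$th term of the lower
central series of the free group on two generators has length at least
$\frac12 n^{1+\eps}$, with $\eps=1/5000$. Earlier lower bounds were linear in
$n$. A word is treated as a layered medium, and its Magnus expansion as a
series of path sums sorted by the number of reflection points. We compare the
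order of the first nonzero term with the volume of the paths that carry it.
As a consequence, a reduced lattice path of length $L$ is determined by the
first $O(L^{1/(1+\eps)})$ levels of its signature.
\end{abstract}

\section{Introduction and algebraic setting}

Let $F$ be the free group on $a,b$, with lower central series $\gamma_1=F$,
$\gamma_{n+1}=[\gamma_n,F]$. The subject of this paper is the growth of
\[
  \alpha(n)=\min\{\text{length of } w : w\in\gamma_n,\ w\ne1\}.
\]
Equivalently, we ask how large a nilpotency class is needed to detect every
word of a given length. The same quantity governs how many iterated integrals
are needed to identify a lattice path.

Fox \cite{fox} proved that $\alpha(n)\ge n/2$, and Malestein and Putman
\cite{mp} improved this to $\alpha(n)\ge n$. Hambly and Lyons \cite{hl}
obtained a linear bound for lattice paths by hyperbolic development, and noted
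that they did not have the best possible estimate. Nested commutators give
$\alpha(n)=O(n^2)$. Elkasapy and Thom \cite{et} showed that the growth exponent
of $\alpha$ is less than $2$, and Elkasapy \cite{elk} lowered it to at most
$\log_\phi2=1.4404\ldots$, where $\phi$ is the golden ratio. To our knowledge
it has remained open whether the exponent exceeds $1$, and even whether
$\alpha(n)/n$ is unbounded. Sublinear detection is known for pairs of
\emph{positive} words \cite{kr}, but these are already separated in the free
metabelian group. Recent work on uniqueness and length recovery
\cite{stt,medwed} concerns the untruncated signature.

In this work we settle both questions by proving
\[
  \alpha(n)\ge\tfrac12\,n^{1+\eps}\quad(n\ge1),\qquad \eps=1/5000 .
\]

Our approach has an analogue in work of George, Ketcheson and LeVeque \cite{gkl}. They
expand a wave in a variable medium according to the number of reflections
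along a path, and control each term by the volume available to its ordered
reflection points. We make a similar comparison between order and volume, in
the opposite direction: if the first terms of the series cancel, how much
volume must be present? Cancellation forces the path to turn back, and each
return costs extra volume.

Several ingredients are borrowed. Removing one central coordinate at a
time is a form of Lazard elimination. The count of circuits in
Lemma~\ref{lem:return} is akin to the bound for the girth of a commutator
subgroup in \cite{et}. We also use Stallings' immersed graphs \cite{stallings}
and a theorem of Bigatti, Geramita and Migliore \cite{bgm} on finite sets of
points. The rest of this section recalls the series and fixes notation.

\subsection{The path series: words as layered media}

Assign to the letters $a,b$ the transfer operators $1+A$, $1+B$, where $A,B$
are noncommuting variables. A word $w$ then has the Magnus expansion
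$\sum_u c_u(w)\,u$, summed over monomials $u$ in $A,B$. The coefficient
$c_u(w)$ is a signed count of ordered $|u|$-tuples of positions in $w$, which
play the part of reflection points.

Let $P_d$ be the complex span of the functions $c_u:F\to\mathbb C$ with
$|u|\le d$, and let $P_{-1}=0$. The following facts are classical
\cite{cfl}, \cite[Chapter 5]{mks}.
\begin{enumerate}
\item[(P1)] $P_dP_{d'}\subset P_{d+d'}$.
\item[(P2)] If $f\in P_d$ and $h\in F$, then $f(\cdot\,h)-f\in P_{d-1}$.
\item[(P3)] Given $f_a,f_b\in P_d$, there is $f\in P_{d+1}$ with
  $f(pt)-f(p)=f_t(p)$ for all $p\in F$ and $t\in\{a,b\}$.
\item[(P4)] Two words agree on $P_d$ if and only if they are congruent modulo
  $\gamma_{d+1}$.
\item[(P5)] $\gamma_n/\gamma_{n+1}$ is free abelian of finite positive rank.
\end{enumerate}

Refine the lower central series to a chain of normal subgroups
$F=N_0\supset N_1\supset\cdots$ with $N_k/N_{k+1}\cong\mathbb Z$. Define $n_k$ by
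\[
  \gamma_{n_k}\supset N_k\supset N_{k+1}\supset\gamma_{n_k+1}.
\]
By (P4), some linear combination $x_k$ of the $c_u$ with $|u|=n_k$ vanishes on
$N_{k+1}$ but not on $N_k$. It satisfies
\begin{equation}\label{additive}
  x_k(hp)=x_k(h)+x_k(p)\qquad(h\in N_k,\ p\in F).
\end{equation}
Thus $x_k$ descends to $F/N_{k+1}$ and is injective on each fibre of
$F/N_{k+1}\to F/N_k$.

\subsection{Cycles: volume and order}

Let $X_k$ be the Cayley graph of $F/N_k$. Its oriented edges are the pairs
$(p,t)$ with $t\in\{a^{\pm1},b^{\pm1}\}$, running from $p$ to $pt$. Let $Y_r$
be the Cayley graph of $F/\gamma_r$. Then $Y_r=X_k$ for the first $k$ with
$n_k=r$, and $\girth Y_r=\alpha(r)$. The graph $X_0=Y_1$ has one vertex and
two loops.

A \emph{chain} is a finitely supported complex function $z$ on oriented edges
with $z(pt,t^{-1})=-z(p,t)$. It is a \emph{cycle} if $\sum_t z(p,t)=0$ at every
vertex. In that case
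\begin{equation}\label{stokes}
  \sum_{p}\sum_{t\in\{a,b\}}z(p,t)\,\bigl(\varphi(pt)-\varphi(p)\bigr)=0
\end{equation}
for every function $\varphi$ on the vertices. A \emph{circuit} is a simple
closed path; the support of a cycle is a union of circuits. The \emph{image}
of a chain under a covering $X_k\to X_l$ is obtained by summing over fibres.
For a function $f$ on the vertices, $fz$ is the chain with
$(fz)(p,t)=f(p)z(p,t)$ for $t\in\{a,b\}$.

Write $P_d^k$ for the elements of $P_d$ that descend to $F/N_k$. These spaces
are invariant under right translation.

\begin{definition}
Let $z\ne0$ be a cycle on $X_k$. Its \emph{volume} $|z|$ is the number of
unoriented edges in its support. Its \emph{order} $\ord z$ is $1+d$, where $d$
is least such that $fz$ has nonzero image on $X_0$ for some $f\in P^k_d$.
\end{definition}

The order is finite because $x_0,\dots,x_{k-1}$ separate the points of $F/N_k$.
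Moreover
\begin{equation}\label{ordlow}
  \ord z\ge n_k .
\end{equation}
Indeed, if $d+1<n_k$, the primitive in (P3) descends to $F/N_k$ by (P4), and
\eqref{stokes} applies. If $z$ has nonzero image $z'$ on $X_l$, then
$|z|\ge|z'|$ and $\ord z\le\ord z'$.

\section{Cycles in a cyclic cover}

In this section we pass from $X_{i+1}$ to $X_i$, and write $x=x_i$. By
\eqref{additive}, the increment $x(pt)-x(p)$ depends only on the image of the
edge $(p,t)$ in $X_i$. We call it $\xi$.

\subsection{Cancellation along a fibre: the linear bound}

\begin{lemma}\label{lem:step}
Let $z\ne0$ be a cycle on $X_{i+1}$, and let $j\ge0$ be least such that $x^jz$
has a nonzero image $z_1$ on $X_i$. Then $z_1$ is a cycle, and the sum of $\xi$
against $z_1$ is zero. Each edge in the support of $z_1$ has at least $j+1$
lifts in the support of $z$. In particular
\begin{equation}\label{step}
  |z|\ge(j+1)|z_1|,\qquad\text{while}\qquad \ord z\le\ord z_1+j\,n_i .
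\end{equation}
\end{lemma}

\begin{proof}
The integer $j$ exists because $x$ is injective on fibres. Apply \eqref{stokes}
to $x^j\varphi$, where $\varphi$ is a function on $X_i$, and expand $(x+\xi)^j$.
Terms containing a power of $x$ below $j$ sum to zero on each fibre. What
remains is \eqref{stokes} for $z_1$ and $\varphi$, so $z_1$ is a cycle. The same
computation with $x^{j+1}$ shows that $j+1$ times the sum of $\xi$ against $z_1$
vanishes.

Over an edge in the support of $z_1$, the values of $z$ form a nonzero measure
that annihilates $1,x,\dots,x^{j-1}$. It therefore has at least $j+1$ atoms.
Finally, if $fz_1$ has nonzero image on $X_0$, then so does $fx^jz$.
\end{proof}

Every nonzero cycle on $X_0$ has order $1$. Since $\ord z_1\ge n_i$, induction
with \eqref{step} gives
\begin{equation}\label{linear}
  |z|\ge\ord z
\end{equation}
for all nonzero cycles on all $X_k$. For a circuit on $Y_n$ this recovers the
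bound $\alpha(n)\ge n$ of \cite{mp}.

\subsection{Walks that turn back}

When the cycle comes from a single walk, the $j+1$ lifts must be joined to one
another. This costs additional length.

\begin{lemma}\label{lem:return}
In Lemma~\ref{lem:step}, suppose that $j\ge1$ and that $z$ is the cycle of a
closed, cyclically reduced walk of length $L$. Then
$L\ge\frac32(j+1)\girth X_i$.
\end{lemma}

\begin{proof}
Put $\lambda=\girth X_i$. Suppose that the support of $z_1$ contains two distinct
circuits $C_1,C_2$. Their symmetric difference contains a circuit, so
\[
  2|z_1|\ge2|C_1\cup C_2|=|C_1|+|C_2|+|C_1\triangle C_2|\ge3\lambda,
\]
and \eqref{step} gives the result.

Otherwise the support of $z_1$ is one circuit $C$, around which $\xi$ sums to
zero. The preimage of $C$ in $X_{i+1}$ is then a vertex-disjoint union of copies
of $C$, and the walk uses edges from at least $j+1\ge2$ of them. It therefore
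contains at least $j+1$ maximal runs of edges that do not lie over $C$.

Each run projects to a reduced path with both ends on $C$ and no edge in $C$.
Closing it by a shortest arc of $C$ gives a nonempty reduced closed path. So the
run has length at least $\lambda-|C|/2$. Adding the edges over $C$, we obtain
\[
  L\ge(j+1)\bigl(|C|+\lambda-|C|/2\bigr)\ge\tfrac32(j+1)\lambda .\qedhere
\]
\end{proof}

\section{Cycles that persist through many covers}

Lemma~\ref{lem:return} gains a fixed factor, however large $j$ may be. We need
a larger gain when most of the order of a cycle comes from coordinates of low
degree. In that situation we show that the support lies on a few algebraic
curves, which right translation must permute.

Let $z\ne0$ be a cycle on $X_k$, and put $s=n_k$. For $1\le m\le s$ define
\[
  \delta(m)=\min\{d:\ fz\text{ has nonzero image on }Y_m
  \text{ for some }f\in P^k_d\}.
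\]
This function is nonincreasing, and $\delta(1)=\ord z-1$.

\begin{proposition}\label{prop:drop}
Let $1\le m<m'\le r\le s$ and $T=\delta(m)-\delta(m')>0$. Suppose that an
integer $\Delta$ satisfies
\begin{equation}\label{hyp}
  \Delta\ge\frac{16\,|z|\,r}{T\,\alpha(m)},\qquad \frac Tr\ge20\Delta^7 .
\end{equation}
Then
\[
  |z|\ge\frac{T\,\alpha(r)}{16\,m'} .
\]
\end{proposition}

The proof occupies this section. It uses two lemmas, which are proved in the
appendix. By a \emph{curve} we mean a finite union of irreducible algebraic
curves, and by a \emph{measure} a finitely supported complex one.

\begin{lemma}\label{lem:curve}
Let $\Delta\ge1$ and $\kappa\ge4\Delta$ be integers. Suppose that a nonzero
measure on $\mathbb C^N$, $N\ge2$, has at most $\Delta\kappa/4$ atoms and
annihilates all polynomials of degree at most $\kappa$. Then its support lies on
a curve of degree at most $\Delta$.
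\end{lemma}

\begin{lemma}\label{lem:branch}
Let a finite graph have minimum degree at least $2$, girth at least $\lambda$,
and at most $\rho\lambda$ edges. Then at most $100\rho^2$ of its vertices have
degree $3$ or more.
\end{lemma}

We also use the following standard facts.
\begin{enumerate}
\item[(C1)] A nonzero measure that annihilates the polynomials of degree at most
  $\kappa$ has at least $\kappa+2$ atoms.
\item[(C2)] Two curves of degree at most $\Delta$ with no common component meet
  in at most $\Delta^2$ points. A nonconstant affine function on an irreducible
  curve of degree at most $\Delta$ takes each value at most $\Delta$ times.
\item[(C3)] Given a curve of degree at most $\Delta$ and a point off it, some
  polynomial of degree at most $\Delta$ vanishes on the curve but not at the point.
\end{enumerate}

\subsection{Visible edges}

Put $\Gamma=F/\gamma_r$ and $\kappa=\lfloor T/r\rfloor\ge20\Delta^7$. By (P4),
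evaluation embeds $\Gamma$ in the dual space $E$ of $P_{r-1}$. By (P2), right
multiplication extends to an action of $F$ on $E$ by unipotent linear maps. By
(P1), a polynomial of degree $d$ on $E$ restricts to an element of $P_{d(r-1)}$.

Fix $D$ with $0\le D\le\delta(m')$. For an oriented edge $(p,t)$ of $Y_r$,
define a linear functional on $P^k_D$ by
\[
  \Phi_{p,t}(f)=\sum_{q\in F/N_k,\ q\mapsto p}f(q)\,z(q,t).
\]
Since $z$ is a cycle,
\begin{equation}\label{transport}
  \sum_t\Phi_{p,t}=0,\qquad
  \Phi_{pt,t^{-1}}(f)=-\Phi_{p,t}\bigl(f(\cdot\,t)\bigr).
\end{equation}
Call the edge \emph{$D$-visible} if $\Phi_{p,t}\ne0$. By \eqref{transport},
visibility does not depend on orientation, and the visible edges form a graph
$W$ with no vertex of degree one. It has at most $|z|$ edges, hence at most
$|z|$ vertices.

For an oriented edge $e=(v,t)$ of $Y_m$, let
\[
  Z_e^D=\{p\in\Gamma:\ p\mapsto v,\ (p,t)\text{ is $D$-visible}\}.
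\]
Choose $f\in P_D^k$ on which none of the finitely many nonzero functionals
$\Phi_{p,t}$ vanishes. For $p$ over $v$, set $\nu_e(p)=\Phi_{p,t}(f)$. This
measure has support exactly $Z_e^D$. Since $D+T-1<\delta(m)$,
\begin{equation}\label{annih}
  \sum_p u(p)\,\nu_e(p)=0\quad
  \text{for all $u\in P_{T-1}$ that descend to $\Gamma$.}
\end{equation}
For negative letters this follows by translating $uf$. In particular, $\nu_e$
annihilates the polynomials of degree at most $\kappa$ on $E$.

If $Z_e^D$ is nonempty, then
\begin{equation}\label{size}
  \frac Tr<|Z_e^D|\le\frac{2|z|}{\alpha(m)}\le\frac{\Delta\kappa}4 .
\end{equation}
The first inequality is (C1), and the last follows from \eqref{hyp}. For the
middle one, start a reduced path in $W$ of length $\lceil\alpha(m)/2\rceil-1$
at each point of $Z_e^D$. Each path has at least $\alpha(m)/2$ distinct
vertices. The paths are disjoint, since a meeting would produce a nontrivial
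element of $\gamma_m$ of length less than $\alpha(m)$.

\subsection{Horizontal curves}

By Lemma~\ref{lem:curve}, each $Z_e^D$ lies on a curve $V_e^D\subset E$ of degree
at most $\Delta$. We discard redundant components, so that each component has a
\emph{private} point, meaning a point of $Z_e^D$ on no other component. In
particular $V_e^D$ is empty when $Z_e^D$ is. We make these choices for positive
letters, and put $V^D_{(vt,t^{-1})}=V^D_{(v,t)}\,t$.

Call an irreducible curve in $E$ \emph{horizontal} if some element of $P_{m'-1}$,
viewed as a linear function on $E$, is nonconstant on it. The action of $F$
preserves this property.

\begin{lemma}\label{lem:horizontal}
A horizontal component $C$ of $V_e^D$ has at least $T/(2m')$ private points.
For $D=\delta(m')$, some $V_e^D$ has a horizontal component.
\end{lemma}

\begin{proof}
Let $p$ be a private point of $C$, and let $y\in P_{m'-1}$ be nonconstant on $C$.
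By (C2) and (C3), there is a polynomial $\psi$ of degree at most $2\Delta$, with
$\psi(p)\ne0$, that vanishes on the other components and at the other points of
$C\cap\{y=y(p)\}$. The measure $\psi\nu_e$ is carried by private points of $C$,
and its image under $y$ is nonzero. By \eqref{annih}, it annihilates $y^i$
whenever $2\Delta r+im'\le T$. As $T\ge4\Delta r$, the first claim follows from (C1).

Now let $D=\delta(m')$. For some $f'\in P_D^k$, the image of $f'z$ on $Y_{m'}$ is
nonzero at some positively oriented edge $e'$. Let $e$ be the edge of $Y_m$
below $e'$, and suppose that $V_e^D$ has no horizontal component. By (P4),
$Z_e^D$ then has at most $\Delta$ images in $F/\gamma_{m'}$, one of which is the
initial vertex of $e'$. A product $u$ of fewer than $\Delta$ elements of
$P_{m'-1}$ is nonzero at that vertex and zero at the other images. So the image
of $uf'z$ on $Y_m$ is nonzero at $e$. Hence $T\le\Delta m'$, contrary to
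\eqref{hyp}.
\end{proof}

From now on, let $D$ be the \emph{least} value for which some $V_e^D$ has a
horizontal component. Write $Z_e=Z_e^D$ and $V_e=V_e^D$.

\subsection{The graph of curves}

Define a labelled graph $\G$ as follows. For each horizontal component $C$ of
$V_{(v,t)}$, take an oriented edge labelled $t$ from the vertex $(v,C)$ to the
vertex $(vt,Ct)$. At most one edge with a given label leaves any vertex.
Counting private points with Lemma~\ref{lem:horizontal} bounds the number of
unoriented edges:
\begin{equation}\label{edges}
  |\G|\le2m'|z|/T .
\end{equation}
To prove Proposition~\ref{prop:drop}, it thus suffices to show that
$\alpha(r)\le8|\G|$.

Every vertex of $\G$ has degree at least $2$. Indeed, a horizontal component $C$
of $V_{(v,t)}$ contains more than $3\Delta^2$ points of $Z_{(v,t)}$. Since $W$
has no vertex of degree one, each of them lies in $Z_{(v,t')}$ for one of the
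three letters $t'\ne t$. By (C2), $C$ is a component of some such $V_{(v,t')}$.

Choose a connected component of $\G$, and suppose first that it is not a circuit.
Its fundamental group then has rank at least two. A spanning tree provides two
closed paths at a vertex $(v,C)$, each of length at most $2|\G|$, that belong to
a free basis. The labelling is an immersion into $X_0$, so it is injective on
fundamental groups \cite{stallings}. The labels $h_1,h_2$ of these paths
therefore do not commute in $F$. They satisfy $Ch_1=Ch_2=C$.

Let $H$ be the Zariski closure of the group that $h_1,h_2$ generate in $GL(E)$.
It is unipotent, hence connected, and it preserves $C$. The stabilizer of a point
$p\in C\cap\Gamma$ thus has codimension at most one in $H$. In a unipotent group
such a subgroup contains the commutator subgroup. So $p[h_1,h_2]=p$ in $\Gamma$,
which means that $[h_1,h_2]\in\gamma_r$. Hence $\alpha(r)\le8|\G|$.

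\subsection{The periodic case}

Suppose now that the chosen component is a circuit, with vertices $(v_i,C_i)$
and labels $t_1,\dots,t_\ell$, indexed modulo $\ell$. Put
\[
  h=t_1\cdots t_\ell,\qquad C=C_0,\qquad e=(v_0,t_1).
\]
Then $Ch=C$, $v_0h=v_0$, and $h\ne1$ in $F$. If $h\in\gamma_r$, then
$\alpha(r)\le|\G|$ and we are done. We assume that $h\notin\gamma_r$ and derive a
contradiction. By (P5), $h$ then acts on $\Gamma$ with infinite orbits.

Let $\Omega$ be the set of points of $C\cap\Gamma$ that lie over $v_0$. It is
invariant under $h$. Call $p\in\Omega$ \emph{bad} if one of the following holds:
\begin{enumerate}
\item[(i)] $D\ge1$ and $p\in Z_e^{D-1}$;
\item[(ii)] $pt_1\cdots t_i\in Z_{(v_i,t)}$ for some $1\le i\le\ell$ and some
  $t\notin\{t_i^{-1},t_{i+1}\}$.
\end{enumerate}

If $p$ is not bad, then \eqref{transport}, applied at each vertex
$pt_1\cdots t_i$, gives
\[
  \Phi_{ph,t_1}(f)=\Phi_{p,t_1}\bigl(f(\cdot\,h)\bigr).
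\]
Also $\Phi_{p,t_1}$ vanishes on $P^k_{D-1}$, which contains $f(\cdot\,h)-f$.
Therefore
\begin{equation}\label{periodic}
  \nu_e(ph)=\nu_e(p)\qquad\text{if $p\in\Omega$ is not bad.}
\end{equation}

We next count the bad points. By the minimality of $D$, the curve $C$ is not a
component of $V_e^{D-1}$. So at most $\Delta^2$ points satisfy (i).

For (ii), let $\Sigma$ be the image of $W$ in $Y_m$. It has minimum degree at
least $2$ and girth at least $\alpha(m)$. By \eqref{size} and \eqref{hyp}, it has
at most $|z|r/T\le\Delta\alpha(m)/16$ edges. By Lemma~\ref{lem:branch}, at most
$\Delta^2$ of its vertices have degree $3$ or more. Condition (ii) can hold at an
index $i$ only if $v_i$ is one of these. Each vertex occurs as $v_i$ for at most
$4\Delta$ indices. For each such index there are two choices of $t$. For either
choice, $C_i$ is not a component of $V_{(v_i,t)}$, because $(v_i,C_i)$ has degree
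$2$ in $\G$. By (C2), the total number of bad points is at most
\[
  \Delta^2+\Delta^2\cdot4\Delta\cdot2\cdot\Delta^2\le9\Delta^5 .
\]

By (C3), there is a polynomial $\psi$ of degree at most $\Delta$ that vanishes on
the other components of $V_e$ but not at some private point of $C$. Then
$\sigma=\psi\nu_e$ is a nonzero measure on $\Omega$. It annihilates the
polynomials of degree at most $\kappa-\Delta$.

For $p\in\Omega$, the map $\tau\mapsto p\exp(\tau\log h)$ is a polynomial map
from $\mathbb C$ to $E$. It takes values in $C$, since it does so at the
integers. It is injective, since the stabilizer of $p$ is a proper algebraic
subgroup of $\mathbb C$. By (C2), its coordinates have degree at most $\Delta$.
Hence $\psi(ph^i)$ is a polynomial in $i$ of degree at most $\Delta^2$.

Consider the finite difference
\[
  \sigma'(p)=\sum_{i=0}^{\Delta^2+1}(-1)^i\binom{\Delta^2+1}{i}\sigma(ph^i).
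\]
By \eqref{periodic}, it vanishes unless one of $p,ph,\dots,ph^{\Delta^2}$ is bad.
So $\sigma'$ has at most $18\Delta^7$ atoms. It is nonzero, because $\sigma$ is
nonzero with finite support and the orbits of $h$ are infinite. It also
annihilates the polynomials of degree at most $\kappa-\Delta$, because $h$ acts
linearly. Since $\kappa-\Delta\ge19\Delta^7$, this contradicts (C1).
Proposition~\ref{prop:drop} is proved. \qed

\section{Relation between length and depth in the lower central series}

\subsection{Superlinear growth}

We now combine the two sources of gain. Put $M=2^{400}$ and recall that
$\eps=1/5000$, so that
\[
  M^\eps=2^{0.08}<15/14 .
\]
The first step is to find a scale at which Proposition~\ref{prop:drop} applies.

\begin{lemma}\label{lem:gap}
Let $s=n_k\ge2$, and assume that $\alpha(r)\ge\frac12r^{1+\eps}$ for all $r<s$.
If a cycle $z$ on $X_k$ has nonzero image on $Y_{\lceil s/M\rceil}$, then
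$|z|\ge s^\eps\ord z$.
\end{lemma}

\begin{proof}
Let $n=\ord z\ge s$, and suppose that $|z|<s^\eps n$. Put
$m_i=\lceil s/2^i\rceil$. Then $\delta(m_{400})=0$, while
$\delta(m_i)=n-1\ge n/2$ for large $i$. Since $\sum_{i\ge400}2^{-i/40}<1/2$,
there is an $i\ge400$ such that, with $R=2^i$,
\[
  T=\delta(m_{i+1})-\delta(m_i)\ge nR^{-1/40}.
\]
Take $m=m_{i+1}$, $m'=m_i$ and $r=\lceil R^{1/20}m'\rceil$. As $T>0$, we have
$m<m'$ and therefore $s/R>1$. It follows that
\[
  m\ge\frac s{2R},\qquad \frac sR\le m'\le\frac{2s}R,\qquad
  r\le4sR^{-19/20}<s .
\]
The assumption on $\alpha(m)$ now gives
\[
  \frac{16|z|r}{T\alpha(m)}\le128\cdot2^{1+\eps}R^{3/40+\eps}\le2^9R^{1/10}.
\]
Let $\Delta=\lceil2^9R^{1/10}\rceil\le2^{10}R^{1/10}$. Since $R^{9/40}\ge2^{90}$,
\[
  T/r\ge\tfrac14R^{37/40}\ge2^{75}R^{7/10}\ge20\Delta^7 .
\]
Thus \eqref{hyp} holds, and Proposition~\ref{prop:drop} yields
\[
  |z|\ge\frac{nR^{-1/40}\,r^{1+\eps}}{32\,m'}
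  \ge\frac{R^{1/40-\eps}}{32}\,s^\eps n>s^\eps n .
\]
This is a contradiction.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For every $k$ and every nonzero cycle $z$ on $X_k$,
\begin{equation}\label{main}
  |z|\ge\tfrac12\,n_k^\eps\,\ord z,\qquad\text{and}\qquad
  \girth X_k\ge\tfrac35\,n_k^{1+\eps}.
\end{equation}
In particular, $\alpha(n)\ge\frac12n^{1+\eps}$ for every $n\ge1$.
\end{theorem}

\begin{proof}
We use induction on $k$, and write $s=n_k$. By \eqref{ordlow}, the second
inequality follows once we show that $|z|\ge\frac35s^\eps\ord z$ for every
circuit $z$.

If $s\le M$, both bounds follow from \eqref{linear}. Let $s>M$. The induction
hypothesis supplies the assumption of Lemma~\ref{lem:gap}, which gives both
bounds when $z$ has nonzero image on $Y_{\lceil s/M\rceil}$.

Otherwise, let $i<k$ be the largest index such that $z$ has zero image on $X_i$,
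and put $m=n_i$. Then $m\ge s/M$, so $m^\eps\ge\frac{14}{15}s^\eps$. Apply
Lemma~\ref{lem:step} to the image of $z$ on $X_{i+1}$. We obtain $j\ge1$ and a
cycle $z_1$ on $X_i$. Put $\rho=\ord z_1/m\ge1$. By \eqref{step},
\begin{equation}\label{up}
  \ord z\le(\rho+j)\,m\le(j+1)\,m\,\frac{\rho+1}2 .
\end{equation}
The support of $z_1$ contains a circuit, so both parts of the induction
hypothesis apply to it. They give
\begin{equation}\label{down}
  |z|\ge(j+1)|z_1|\ge\tfrac12(j+1)\,m^{1+\eps}\max(\rho,\beta),
  \qquad \beta=\tfrac65 .
\end{equation}
If $z$ is a circuit, its projection to $X_{i+1}$ is a closed, cyclically reduced
walk of length $|z|$. Lemma~\ref{lem:return} then shows that the lower bound for
$|z|$ in \eqref{down} holds with $\beta=\frac32\cdot\frac65=\frac95$.

The function $\max(\rho,\beta)/(\rho+1)$ is smallest at $\rho=\beta$. Dividing
\eqref{down} by \eqref{up} therefore gives
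\[
  \frac{|z|}{\ord z}\ge\frac{\beta}{\beta+1}\,m^\eps
  \ge\frac{14}{15}\cdot\frac{\beta}{\beta+1}\,s^\eps .
\]
The coefficient of $s^\eps$ is $\frac{28}{55}>\frac12$ when $\beta=\frac65$, and
it is $\frac35$ when $\beta=\frac95$. This completes the induction.
\end{proof}

\begin{corollary}
Two distinct reduced lattice paths in $\mathbb Z^d$, starting at the origin and
of length at most $L$, are distinguished by their signatures truncated at any
level $N\ge(8dL)^{1/(1+\eps)}$.
\end{corollary}

\begin{proof}
Regard the paths as words $w,w'$ in the free group $F_d$ of rank $d$. The
signature is the Magnus expansion after each variable $A$ is replaced by $e^A-1$.
So the truncated signatures agree exactly when $w^{-1}w'\in\gamma_{N+1}(F_d)$.
Embed $F_d$ in $F$ by sending the $i$th generator to $a^{i-1}ba^{1-i}$. Agreement
would give a nontrivial element of $\gamma_{N+1}$ of length at most $4dL$. By
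Theorem~\ref{thm:main}, $(N+1)^{1+\eps}\le8dL$, which is false.
\end{proof}

\subsection{Examples}

Three examples indicate why the argument takes the form it does.

The commutator $[a,b]$ traces a unit square in the grid $Y_2$. This cycle has
volume $4$ and order $2$. It is the smallest case of the returns counted in
Lemma~\ref{lem:return}.

Next take $\ell+1$ adjacent unit squares in a row of $Y_2$, with coefficients
$(-1)^i\binom\ell i$. The resulting cycle has volume $3\ell+4$ and order
$\ell+2$. So on a fixed graph the volume can be linear in the order, and the gain
in \eqref{main} has to be expressed through $n_k$. Lemma~\ref{lem:gap} says that
such a ladder cannot be lifted through many covers without a large increase in
volume.

Finally, modulo a prime $p$ the Magnus expansion of $a^{p^j}$ is $1+A^{p^j}$.
The linear bound is therefore sharp in positive characteristic. Characteristic
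zero entered our proof through the division by $j+1$ in Lemma~\ref{lem:step}, and
through the connectedness of unipotent groups and the infinite orbits in
Section~3.

\section{Conclusions}

We have shown that the growth exponent of $\alpha$ is strictly greater than one.
Together with \cite{elk}, this gives
\[
  1.0002\le\liminf_{n\to\infty}\frac{\log\alpha(n)}{\log n}
  \le\limsup_{n\to\infty}\frac{\log\alpha(n)}{\log n}\le1.4404\ldots
\]
The gain has two sources:
\begin{itemize}
\item If a cycle cancels in a nearby quotient, its circuits must turn back, and
  the returns add a fixed fraction to the volume.
\item If a cycle survives in a distant quotient, a small support would lie on a
  few algebraic curves. The symmetries of those curves would then produce a word
  that is too short for its depth.
\end{itemize}
We have not optimized $\eps$. The exact exponent, and in particular whether
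Elkasapy's construction is optimal, remains open.

\appendix

\section{Proof of Lemma \ref{lem:curve}}

For a finite set $Z\subset\mathbb P^N$, let $H(i)$ be the first difference of its
Hilbert function. It is the Hilbert function of a standard graded algebra, and
$\sum_iH(i)=|Z|$. We use two published results.
\begin{itemize}
\item Macaulay's growth bound (see \cite{bgm}): if $H(i)\le i$, then
  $H(i+1)\le H(i)$.
\item \cite[Theorem 3.6]{bgm}, a consequence of Gotzmann's theorems: suppose
  that $H(d)=H(d+1)=c$ with $0<c\le d$. Then the forms of degree at most $d$ that
  vanish on $Z$ generate the saturated, $d$-regular ideal of a scheme $V$ of
  dimension one and degree $c$. The scheme $V$ may have isolated points.
\end{itemize}

\begin{proof}
Let $Z$ be the support of the measure. The interval
$[\Delta,\Delta+\lceil\kappa/4\rceil]$ contains more than $\kappa/4$ integers, so
one of them satisfies $H(i)\le\Delta\le i$. From there on $H$ is nonincreasing.
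Hence $H(d)=H(d+1)=c\le\Delta$ for some $d$ with
$\Delta\le d\le i+\Delta\le\kappa$.

No polynomial of degree at most $d$ is nonzero at exactly one point of $Z$,
because the measure annihilates it. If $c=0$, polynomials of degree at most $d$
would interpolate all functions on $Z$. So $c>0$, and we obtain a scheme
$V\supset Z$ as above.

By regularity, $H^1(\mathcal I_V(d))=0$, so forms of degree $d$ restrict onto
$H^0(\mathcal O_V(d))$. Each isolated point of $V$ is thus separated from the
rest of $V$ by such a form, and cannot belong to $Z$. Hence $Z$ lies on the
one-dimensional components of $V$, whose total degree is at most $c\le\Delta$.
\end{proof}

\section{Proof of Lemma \ref{lem:branch}}

\begin{proof}
We may assume that the graph is nonempty, so that $\rho\ge1$. It has at most
$\rho\lambda$ vertices, which settles the case $\lambda\le10$.

For $\lambda>10$, put $\ell=\lfloor\lambda/10\rfloor$. Choose a maximal set of
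vertices at mutual distances greater than $2\ell$, and let $N$ be its size. The
balls of radius $\ell$ about these vertices are disjoint, and each has at least
$\ell+1>\lambda/10$ vertices. So $N\le10\rho$.

Breadth-first search from the chosen vertices gives a spanning forest of $N$
trees, each of depth at most $2\ell$. Since $8\ell+2<\lambda$, no further edge
joins a tree to itself, and at most one joins any two trees. The number of edges
therefore exceeds the number of vertices by at most $N^2/2$. It follows that
$\sum_v(\deg v-2)\le N^2\le100\rho^2$, and every term of this sum is nonnegative.
\end{proof}

\end{document}
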